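\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{Rlemma}{Lemma}
\renewcommand{\theRlemma}{R\arabic{Rlemma}}
\newtheorem{Clemma}{Lemma}
\renewcommand{\theClemma}{C\arabic{Clemma}}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbf C}
\newcommand{\R}{\mathbf R}
\newcommand{\PP}{\mathbf P}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\U}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\newcommand{\wt}{\widetilde}
\newcommand{\Nm}{\operatorname{Nm}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\pr}{\operatorname{pr}}

\begin{document}

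\title{Curves near a curve of higher genus in a Calabi--Yau 3--fold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nonsingular curve of genus at least 2 in a Calabi--Yau 3--fold is infinitesimally rigid if its normal bundle is general. It is shown that every neighborhood of such a curve nevertheless contains infinitely many other compact curves. No condition is imposed on the 3--fold beyond first order. The result is a weak form of Hartshorne's conjecture on moving multiples, and it applies to curves on the general quintic. The proof glues multisections of the normal bundle along a graph formed from a long cycle and a binary tree.
\end{abstract}

\maketitle

\section{Introduction and Results}

\subsection{BPS invariants and local models}
Let $X$ be a Calabi--Yau 3--fold. The Gopakumar--Vafa formula \cite{GV} writes the Gromov--Witten invariants of $X$ as sums of multiple cover contributions, weighted by BPS invariants. The BPS invariants are integers \cite{IP} and vanish in high genus \cite{DIW}. Behind the formula lies the expectation that the theory of $X$ is assembled from the theories of its individual curves. Bryan and Pandharipande \cite{BP1} defined the local invariants of a curve $C\subset X$ whenever the covers of $C$ are open in the moduli space of stable maps. They pointed out that it is unclear how far curves of higher genus can be separated from their surroundings in algebraic geometry.

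In symplectic geometry the question has a good answer. For a generic compatible almost complex structure, embedded curves are super-rigid \cite{We}. Moreover, the proof of integrality in \cite{IP} rests on local models, one for each genus, in which a neighborhood of a curve contains no other curve of any degree. We will show that complex geometry has no such models when the genus is at least 2 and the normal bundle is general.

\subsection{Solitary curves}
Let $C$ be a nonsingular connected compact curve of genus $g$ in a complex 3--fold $X$, and let $N$ be its normal bundle. If $X$ is Calabi--Yau, then $\det N\cong\omega_C$.

\begin{definition}
The curve $C\subset X$ is \emph{solitary} if some Euclidean neighborhood of $C$ contains no irreducible compact curve other than $C$.
\end{definition}

For example, a rational curve with $N\cong\OO(-1)\oplus\OO(-1)$ can be contracted \cite{Gr}, and so is solitary. A solitary curve has well-defined local invariants in all degrees and genera, and they make up the entire theory of a neighborhood.

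Now let $g\geq2$. The case of general $N$ was studied in \cite{BP2}. There it is shown that $N$ acquires no sections on covers of degree at most 2, while in genus 3 it always acquires a section on some triple cover. Such a section is a curve in the total space of $N$. It need not give a curve in $X$, since its deformations are obstructed by the higher order neighborhoods of $C$.

A stable bundle of positive degree is ample \cite{Ha2}. The following classical conjecture \cite{Ha1} therefore applies.

\begin{conjecture}[Hartshorne]\label{conj:H}
If a nonsingular curve in a nonsingular projective variety has ample normal bundle, then some multiple of it moves in an algebraic family.
\end{conjecture}

The conjecture holds for the zero section of an ample bundle \cite{CF}, and a numerical version was proved by Ottem \cite{Ot}. The analogous statement for surfaces is false \cite{FL}. The case of curves appears to be open. In a Calabi--Yau 3--fold all spaces of curves have virtual dimension 0, so no motion is predicted by a dimension count. Conjecture~\ref{conj:H} implies that a curve with ample normal bundle is not solitary. It is this consequence which we prove.

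\subsection{Results}
Let $\U_g$ be the moduli space of pairs $(C,N)$, where $C$ has genus $g$ and $N$ is a stable bundle of rank 2 with $\det N\cong\omega_C$.

\begin{theorem}\label{thm:main}
Let $g\geq2$. There is a Zariski open subset $\U_g^\circ\subset\U_g$, meeting the fiber over every curve, with the following property. If $X$ is any complex 3--fold containing $C$ and $(C,N_{C/X})\in\U_g^\circ$, then every neighborhood of $C$ contains infinitely many irreducible compact curves.
\end{theorem}

The 3--fold need not be compact, algebraic or general. The bundles in $\U_g^\circ$ have no sections, so $C$ itself is a reduced point of its Hilbert scheme.

\begin{corollary}\label{cor:quintic}
A general quintic 3--fold in $\PP^4$ contains nondegenerate nonsingular curves of degree 6 and genus 2. Each of them is infinitesimally rigid, and every neighborhood of each contains infinitely many algebraic curves.
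\end{corollary}

\begin{remark}
Theorem~\ref{thm:main} falls short of Conjecture~\ref{conj:H}. For projective $X$ it gives an alternative: either a multiple of $C$ moves, or curves of unbounded degree accumulate on $C$. We do not decide which occurs. In the first case, the covers of $C$ fail to be open in some moduli space of stable maps. In the second, no single neighborhood isolates $C$ in all degrees. We also do not treat special normal bundles, except through the criterion of Theorem~\ref{thm:block} below.
\end{remark}

Theorem~\ref{thm:main} is the combination of an analytic result and an algebraic one.

\subsubsection{The gluing theorem}
Let $Y$ be the total space of $N$, and let $E$ be the Euler vector field. An isomorphism $\det N\cong\omega_C$ gives a nowhere vanishing 3--form $\Omega$ on $Y$. Scalar multiplication by $r$ multiplies $\Omega$ by $r^2$.

Let $\phi:B\to Y$ be an immersion of a compact nodal curve, with normal bundle $N_B$, and let $\wt B$ be the normalization. A \emph{crossing of ratio} $r\in\C^*$ is an ordered pair $(P,P')$ of distinct points of $\wt B$ such that $\phi(P)=r\phi(P')$, and such that $T_{\phi(P)}Y$ is spanned by $E$, the tangent line of $\phi$ at $P$, and the tangent line of $r\phi$ at $P'$.

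\begin{definition}\label{def:block}
A \emph{block} is an immersion $\phi:B\to Y$, with all components of $\wt B$ of genus at least 2, satisfying:
\begin{enumerate}
\item[(i)] Every node of $B$ is a crossing, and $h^0(N_B)=1$.
\item[(ii)] There are crossings $z_1,z_2,w$ of ratios $1,1,r$ with $r\notin\R$, formed by six distinct nonsingular points of $B$.
\item[(iii)] If $\overline B$ is obtained from $B$ by identifying the two points of $z_1$, then $h^0(N_{\overline B})=1$.
\end{enumerate}
\end{definition}

In (i) and (iii), the one section is given by $E$.

\begin{theorem}\label{thm:block}
Let $C\subset X$ have normal bundle $N$ with $\det N\cong\omega_C$. If the total space of $N$ carries a block, then $C$ is not solitary.
\end{theorem}

A copy of $B$ of size $u$ is prevented from deforming into $X$ by a single obstruction $W(u)$. If $W$ vanishes identically, we are done. Otherwise we join many copies by small necks, which transmit the obstruction from one copy to the next. A long cycle of copies produces a small \emph{constant} obstruction. A binary tree with $n$ vertices produces approximately $nW(u)$. The two cancel at a value of $u$ which tends to 0 as $n$ grows. The gluing problem is reduced to finite dimensions in Section~\ref{sec:red} and solved in Section~\ref{sec:exist}.

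\subsubsection{The existence of blocks}

\begin{theorem}\label{thm:general}
Let $g\geq2$. There is a Zariski open subset $\U_g^\circ\subset\U_g$, meeting the fiber over every curve, such that for $(C,N)\in\U_g^\circ$ we have $H^0(N)=0$ and the total space of $N$ carries a block.
\end{theorem}

The block is a union of two triple covers of an \'etale double cover of $C$. The calculation is made in Section~\ref{sec:calc}. Theorem~\ref{thm:main} follows, since any finite set of curves other than $C$ can be excluded by shrinking the neighborhood.

\subsection{Sources of the method}
Cube roots of sections of line subbundles are used in \cite{BP2} to disprove 3--rigidity, and we take the idea from there. The deformation argument for subbundles in Section~\ref{sec:proof} is that of Thaddeus given in the same paper. The reduction of a gluing problem to balancing conditions on necks is familiar from the work of Kapouleas \cite{Ka} and Traizet \cite{Tr}. The conclusion of Theorem~\ref{thm:main} is analogous to the Birkhoff--Lewis theorem on periodic orbits \cite{BL}, and to Arnold's materialization of resonances near elliptic curves \cite{Ar}. In contrast to the Birkhoff--Lewis theorem, no twist condition is needed here.

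\section{Reduction of the gluing problem}\label{sec:red}

In this section we write down the equations for gluing copies of a block along a graph. We then solve all but finitely many of them, with bounds independent of the graph.

We use the standard description of the normal bundle of an immersed nodal curve. At a node $(P,P')$, choose local coordinates $\xi,\xi'$, and let $\phi'(P),\phi'(P')$ be the corresponding derivatives. A section of $N_B$ is a meromorphic section $\nu$ of the normal bundle of $\wt B$ which is holomorphic away from the nodes and satisfies two conditions at each node:
\begin{enumerate}
\item[(N1)] The polar parts of $\nu$ are $\eps\phi'(P')/\xi$ and $\eps\phi'(P)/\xi'$, for one number $\eps$.
\item[(N2)] If $\psi$ is a local submersion $Y\to\C$ vanishing on both branches, then the holomorphic function $d\psi(\nu)$ has the same value at $P$ and $P'$.
\end{enumerate}

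\subsection{Charts}
Let $u:\X\to\C$ be the deformation of $X$ to the normal cone of $C$, and let $\pr:\X\to X$ be the projection. In local coordinates $(t,x,u)$ with $x\in\C^2$, we have $\pr(t,x,u)=(t,ux)$. The fiber $\X_0$ is $Y$, and $\pr$ identifies every other fiber with $X$. The action $r\cdot(t,x,u)=(t,rx,u/r)$ of $\C^*$ extends scalar multiplication on $Y$ and preserves $\pr$.

Let $(P,P')$ be a node of $B$ or one of $z_1,z_2,w$, and let $r$ be its ratio. Since $E\neq0$ at $\phi(P)$, there is a chart $(y,u)$ of $\X$ at $\phi(P)$, with $y\in\C^3$, such that
\[
y(e^\tau\cdot m)=y(m)+\tau\mathbf k
\]
for small $\tau$. Here $\mathbf k$ is the third basis vector; one may take $y=(t,x_2/x_1,\log x_1)$. At $\phi(P')$ we use the chart given by $m\mapsto y(r\cdot m)$. In these charts, $\phi'(P),\phi'(P'),\mathbf k$ form a basis of $\C^3$. Around all such points $P,P'$ choose disjoint closed discs $|\xi|\leq3$ in $\wt B$ which map into the charts.

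For $b\in\wt B$, choose a holomorphic map from a neighborhood of $\phi(b)$ in $\X$ to $T_{\phi(b)}Y$ which vanishes at $\phi(b)$ and whose derivative along $Y$ is the identity. By a partition of unity, we may choose it to depend smoothly on $b$ and to equal $y-y(\phi(b))$ for $b$ in the discs. Inverting these maps along the fibers of $u$, we associate to each small section $\nu$ of $\phi^*T_Y$ and each small $u$ a map $f:\wt B\to\X_u$. On the discs, $f=\phi+\nu$.

Let $\mathcal A$ be the space of $C^{1,1/2}$ sections of $\phi^*T_Y$ which are holomorphic on the unit discs $|\xi|<1$. Let $\mathcal B$ be the space of $C^{0,1/2}$ forms of type $(0,1)$ with values in $\phi^*T_Y$ which vanish on the unit discs. The operator $\dbar:\mathcal A\to\mathcal B$ computes $H^*(\phi^*T_Y)$. Let $\mathcal H$ be a space of smooth Beltrami differentials, supported outside the discs $|\xi|\leq3$, which maps isomorphically to $H^1(T_{\wt B})$. Transporting $\dbar f-\mu\,\partial f$ back to $\phi^*T_Y$ by the derivative of the above maps gives
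\[
\mathcal D(u,\nu,\mu)\in\mathcal B .
\]
The map $\mathcal D$ is holomorphic near the origin of $\C\times\mathcal A\times\mathcal H$. It equals $\dbar\nu$ on the discs, and its linearization in $(\nu,\mu)$ is $\dbar\nu-d\phi(\mu)$.

\subsection{The equations}
A \emph{graph} will mean a finite directed graph $\Gamma$ in which each edge has one of the types $z_1,z_2,w$. Each vertex may have at most one outgoing and one incoming edge of each type. Let $r_e$ be the ratio of the type of $e$.

Take a copy of $\wt B$ for each vertex $v$, with data $(u_v,\nu_v,\mu_v)$. A \emph{neck} is either a node $(P,P')$ of one copy, or an edge $e:v\to v'$ of type $(P,P')$. In the second case, $P$ lies on the copy $v$ and $P'$ lies on the copy $v'$. Each neck has small parameters $s,s',\eps,\tau$, with $\tau=0$ for a node. Let $f_P(\xi)$ and $f_{P'}(\xi')$ be the maps on its two discs, written in the charts. Set
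\[
g_P(\xi)=f_{P'}\Big(s'+\frac{\eps}{\xi-s}\Big)-f_{P'}(s'),
\]
and define $g_{P'}$ symmetrically. Let $\beta(\xi)$ be a cutoff function equal to 1 for $|\xi|\leq3/2$ and to 0 for $|\xi|\geq2$. The form $g_P\,\dbar\beta\in\mathcal B$ depends holomorphically on all of the data, since $f_{P'}$ is evaluated only near the center of its disc.

Let $\theta=\Omega(E,d\phi,\,\cdot\,)$, a nonzero holomorphic 1--form on $\wt B$ with values in $\phi^*T_Y^*$. Choose a smooth form $\alpha\in\mathcal B$, supported outside the discs $|\xi|\leq3$, such that $I=\int\theta\wedge\alpha$ is nonzero. Choose a continuous linear functional $\ell$ on $\mathcal A$ with $\ell(E\circ\phi)=1$. We introduce one more unknown $o_v\in\C$ for each vertex, and consider the system
\begin{align}
\mathcal D(u_v,\nu_v,\mu_v)+\sum_P g_P\,\dbar\beta&=o_v\alpha,\qquad \ell(\nu_v)=0&&\text{for each vertex,}\label{eq:V}\\
f_P(s)&=f_{P'}(s')+\tau\mathbf k&&\text{for each neck.}\label{eq:E}
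\end{align}
The sum runs over the ends of necks lying on the copy $v$. For an edge $e$, we write $\tau=\tau_e$ and $\eps=\gamma_e\eps_e$. The nonzero constant $\gamma_e$ depends only on the type of $e$, and will be fixed in the proof of Lemma~\ref{R2}. We regard the $u_v$ and the $\eps_e$ as parameters, and everything else as unknown.

\begin{proposition}\label{prop:red}
There is a ball about the origin in the sup norm on the parameters $(u_v,\eps_e)$, of radius independent of $\Gamma$, on which the system \eqref{eq:V}, \eqref{eq:E} has a unique small solution. The solution is holomorphic, vanishes at the origin, and is bounded independently of $\Gamma$.

Suppose further that all $u_v$ are nonzero and that
\begin{equation}\label{eq:bal}
o_v=0\ \text{ for every vertex},\qquad u_{v'}=r_e\exp(\tau_e)\,u_v\ \text{ for every edge }e:v\to v'.
\end{equation}
Then $X$ contains an irreducible compact curve other than $C$, within distance $O(\max|u_v|)$ of $C$.
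\end{proposition}

\begin{proof}
We linearize in the unknowns at the origin. There the terms $g_P$ coming from edges contribute nothing, so each vertex can be considered separately, together with its nodes.

First omit $o_v$ and $\ell$. The linearized equations are
\begin{gather*}
\dbar\nu-d\phi(\mu)+\sum_P\frac{\eps\phi'(P')}{\xi}\,\dbar\beta=0,\\
\nu(P)+s\phi'(P)=\nu(P')+s'\phi'(P')\quad\text{at each node}.
\end{gather*}
The bundle $\phi^*T_Y$ has degree 0, so $\dbar$ has index $3\chi(\OO_{\wt B})=-\dim\mathcal H$. Each node adds three unknowns and three equations. The index is therefore 0.

Given a solution, the section $\hat\nu=\nu+\sum\eps\beta\phi'(P')/\xi$ projects to a meromorphic normal field satisfying (N1). Such a field determines $(\nu,\mu)$, and every such field arises, because $H^0(T_{\wt B})=0$ and $\mathcal H\cong H^1(T_{\wt B})$. The value of $d\psi(\hat\nu)$ at $P$ is $d\psi(\nu(P))$ plus $\eps$ times the Hessian of $\psi$ on $\phi'(P),\phi'(P')$. The same Hessian term appears at $P'$. So the equation at a node can be solved for $s,s'$ exactly when (N2) holds. The kernel is thus $H^0(N_B)$, which is spanned by $E\circ\phi$.

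The functional $\int\theta\wedge(\,\cdot\,)$ vanishes on $\dbar\nu$ and on $d\phi(\mu)$. It also vanishes on the two terms belonging to a node, whose residues are opposite. Hence it spans the dual of the cokernel. With $o_v$ and $\ell$ restored, the linearization at each vertex is an isomorphism.

The linearization of \eqref{eq:E} at an edge can then be solved uniquely for $s,s',\tau$, since $\phi'(P),\phi'(P'),\mathbf k$ form a basis. So the full linearization is invertible in the sup norm, with a bound independent of $\Gamma$. The equations are holomorphic and uniformly bounded on a fixed ball. The first assertion follows from the implicit function theorem.

For the second, give the copy $v$ the complex structure $\mu_v$, and plumb each neck by $(\xi-s)(\xi'-s')=\eps$. If $\eps=0$, this forms a node. On the discs, replace $f_P$ by $F_P=f_P+\beta g_P$. By \eqref{eq:V} with $o_v=0$, the resulting maps are holomorphic. On the overlap in a neck, \eqref{eq:E} gives
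\[
F_P(\xi)=f_P(\xi)+f_{P'}(\xi')-f_{P'}(s')=F_{P'}(\xi')+\tau\mathbf k .
\]
By \eqref{eq:bal}, the two points of $\X$ so defined differ by the action of $r_e\exp(\tau_e)$, and have the same image under $\pr$. We obtain a holomorphic map from a compact nodal curve to $X$. Since the pieces lie in a fixed compact subset of $\X$, the image is within $O(\max|u_v|)$ of $C$. On the circles $|\xi|=3$ the map is nonconstant and has $x\neq0$ and $u\neq0$. So some component of the image is a curve other than $C$.
\end{proof}

\section{Existence of nearby curves}\label{sec:exist}

Here we solve the equations \eqref{eq:bal} and prove Theorem~\ref{thm:block}. We regard $o_v$ and $\tau_e$ as functions of the parameters. Let $W(u)$ be the function $o_v$ for the graph with one vertex and no edges. We will use three properties of these functions.

\begin{Rlemma}\label{R1}
The terms of degree $n$ in the Taylor series of $o_v$ and $\tau_e$ depend only on the part of $\Gamma$ within distance $n+1$ of $v$ or $e$, and involve only the parameters of that part.
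\end{Rlemma}

\begin{Rlemma}\label{R2}
For a suitable choice of the constants $\gamma_e$,
\[
o_v=W(u_v)+\sum_{e\text{ leaving }v}(r_e^2+\rho^+_e)\,\eps_e-\sum_{e\text{ entering }v}(1+\rho^-_e)\,\eps_e .
\]
The functions $\rho^\pm_e$ are holomorphic, uniformly bounded on a fixed ball, and zero at the origin. Their terms of degree $n$ involve only parameters within distance $n+2$ of $e$.
\end{Rlemma}

\begin{Rlemma}\label{R3}
Let $\Gamma$ have one vertex and one edge, of type $z_1$. There is a constant $c\neq0$ such that, for $u=0$,
\[
\tau=c\,\eps+O(\eps^2),\qquad o=c\,\eps^2+O(\eps^3).
\]
\end{Rlemma}

The graph we use depends on two large integers $T$ and $S$. It contains a cycle with vertices $v_0,\dots,v_{T+1}$ and edges $e_j:v_j\to v_{j+1}$, where $v_{T+2}=v_0$. The edge $e_T$ has type $w$, and the other $e_j$ have type $z_1$. An edge $e_*$ of type $z_2$ leads from $v_0$ to the root of a complete binary tree with $S$ levels. The two edges leaving each inner vertex of the tree have types $z_1$ and $z_2$. We count $e_*$ as an edge of the tree. The root has level 1, and the level of an edge is the level of its head.

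From now on, the constants in $O(\cdot)$ are independent of $T$ and $S$. The next lemma solves the equations along the cycle, except at $v_0$.

\begin{Clemma}\label{C1}
Let $A_*=(r^{-1}-1)^2/c$, and let $T$ be sufficiently large. Suppose that $|u_v|\leq T^{-3}$ for all vertices, and that $|\eps_e|\leq4|A_*|/T$ for all edges of the tree. Then the equations
\begin{equation}\label{eq:cycle}
o_{v_1}=\dots=o_{v_{T+1}}=0,\qquad \sum_{j=0}^{T+1}\tau_{e_j}=-\Log r
\end{equation}
have a solution $\eps_{e_0},\dots,\eps_{e_{T+1}}$ of size $O(1/T)$, depending continuously on the other parameters. For this solution,
\begin{equation}\label{eq:load}
\eps_{e_*}-o_{v_0}=\frac{A_*}{T}\big(1+O(1/T)\big).
\end{equation}
\end{Clemma}

The four lemmas are proved in the subsections below. Granting them, we prove the theorem.

\begin{proof}[Proof of Theorem~\ref{thm:block}]
If $W\equiv0$, apply Proposition~\ref{prop:red} to the graph with one vertex and let $u\to0$. Otherwise write
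\[
W(u)=u^k\,b(u),\qquad b(0)\neq0,\quad k\geq1 .
\]
Fix a large $T$. Put $\delta=2^{-S/2k}$, and take $S$ so large that $S\delta\leq T^{-3}$. Let $\mathcal K$ be the polydisc
\[
|u_v|\leq\delta\ \text{ for all vertices},\qquad |\eps_e|\leq 4|A_*|\,2^{-i}/T\ \text{ for tree edges of level }i.
\]
For each point of $\mathcal K$, determine the $\eps_{e_j}$ by Lemma~\ref{C1}. Then $o_v$, $\tau_e$ and $\rho_e^\pm$ are continuous functions on $\mathcal K$.

For a tree edge $e$ of level $i$, we claim that
\begin{equation}\label{eq:decay}
|\tau_e|+|\rho_e^\pm|=O(2^{-i/2}/T+\delta).
\end{equation}
All parameters are $O(1/T)$, and those within distance $i/2$ of $e$ are $O(2^{-i/2}/T+\delta)$. By Lemmas~\ref{R1} and \ref{R2}, the Taylor terms of degree at most $i/2-2$ involve only the latter. The remaining terms have degree at least $\max(1,i/2-2)$, so their sum is $O(2^{-i/2}/T)$ by the Cauchy estimates. This proves the claim. In particular, the sum of the quantities \eqref{eq:decay} along any directed path in the tree is $O(1/T)$.

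We now define a continuous map $(u_v,\eps_e)\mapsto(\hat u_v,\hat\eps_e)$ on $\mathcal K$. The coefficients $\tau_e$, $\rho^\pm_e$, $b(u_v)$ are evaluated at the given point. Start with a number $\hat u_{v_0}=\hat u$, and impose
\[
\hat u_{v'}=r_e\exp(\tau_e)\,\hat u_v
\]
along every edge except $e_{T+1}$. Then $\hat u_v=O(\hat u)$ on the cycle, and $\hat u_v=\hat u\,(1+O(1/T))$ on the tree. Next, working from the leaves towards the root, determine the $\hat\eps_e$ by
\[
b(u_v)\,\hat u_v^k+\sum_{e\text{ leaving }v}(1+\rho^+_e)\,\hat\eps_e-\sum_{e\text{ entering }v}(1+\rho^-_e)\,\hat\eps_e=0
\]
for all vertices $v$ of the tree. An edge of level $i$ leads to a subtree with $n_i=2^{S-i+1}-1$ vertices. By \eqref{eq:decay},
\[
\hat\eps_e=b(0)\,n_i\,\hat u^k\,\big(1+O(1/T)\big),
\]
where the last factor does not depend on $\hat u$. Finally, choose $\hat u$ so that $\hat\eps_{e_*}=\eps_{e_*}-o_{v_0}$. By \eqref{eq:load}, this means
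\begin{equation}\label{eq:u}
\hat u^k=\frac{A_*}{T\,b(0)\,n_1}\big(1+O(1/T)\big),
\end{equation}
and a nonzero $k$th root can be chosen continuously on $\mathcal K$.

Since $n_i/n_1\leq2^{1-i}$, we have $|\hat\eps_e|\leq 2^{1-i}|A_*|(1+O(1/T))/T$. Also $\hat u_v=O(2^{-S/k})$. Hence, for $T$ large and then $S$ large, the map sends $\mathcal K$ to itself. By Brouwer's theorem it has a fixed point.

At the fixed point, $o_v=0$ on the tree by Lemma~\ref{R2}, at $v_0$ by the choice of $\hat u$, and on the rest of the cycle by \eqref{eq:cycle}. The relation between $u_v$ and $u_{v'}$ holds for $e_{T+1}$ by the last equation of \eqref{eq:cycle}, and for the other edges by construction. All $u_v$ are nonzero by \eqref{eq:u}. So Proposition~\ref{prop:red} gives a curve other than $C$ within distance $O(2^{-S/k})$ of $C$. Letting $S\to\infty$ completes the proof.
\end{proof}

\subsection{Properties of the reduced equations: the proofs of Lemmas \ref{R1}--\ref{R3}}

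\begin{proof}[Proof of Lemma~\ref{R1}]
Solve the system degree by degree, using the triangular form of its linearization. The terms of degree $n$ at a vertex are determined by the terms of lower degree at that vertex, its edges and its neighbors. The terms of degree $n$ at an edge are determined by its terms of lower degree and by the terms of degree at most $n$ at its two ends. The lemma follows by induction.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{R2}]
If $\eps_e=0$ for all edges at $v$, then the equations at $v$ are those of the graph with one vertex. Hence $o_v=W(u_v)$ in that case. Integrating the derivatives of $o_v$ with respect to these $\eps_e$ gives an expression of the required shape. Its coefficients have the stated locality by Lemma~\ref{R1}. It remains to find their values at the origin.

Let $e:v\to v'$ have type $(P,P')$. Pair the linearization of \eqref{eq:V} at $v$ with $\theta$. By Stokes' theorem,
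\begin{equation}\label{eq:res}
I\,\frac{\partial o_v}{\partial\eps_e}(0)=\oint_{|\xi|=1}\theta\Big(\frac{\gamma_e\phi'(P')}{\xi}\Big)=2\pi i\,\gamma_e\,\Omega\big(E,\phi'(P),\phi'(P')\big).
\end{equation}
The value of $\Omega$ is nonzero because $(P,P')$ is a crossing. We choose $\gamma_e$ so that the derivative is $r_e^2$. At $P'$ the two tangent vectors are interchanged, and $\Omega$ is multiplied by $r_e^{-2}$ in the chart used there. So the corresponding derivative of $o_{v'}$ is $-1$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{R3}]
By Lemma~\ref{R2}, we may write $\tau=c\eps+O(\eps^2)$ and $o=\kappa\eps^2+O(\eps^3)$. Suppose that $c=0$. Then the derivative of the solution at $\eps=0$ satisfies the linearized equations of $\overline B$. It gives a section of $N_{\overline B}$ with a pole at the new node, contrary to Definition~\ref{def:block}(iii). So $c\neq0$.

We show that $\kappa=c$. Let $\vartheta=\Omega(E,\cdot,\cdot)$, so that $d\vartheta=2\Omega$. Let $\Sigma$ be the complement in $\wt B$ of the unit discs at the ends of all necks. Let $F:\Sigma\to Y$ be the map $f$, modified on the discs as in the proof of Proposition~\ref{prop:red}. Writing $\dot F$ for its derivative in $\eps$, we have
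\begin{equation}\label{eq:var}
\frac{d}{d\eps}\int_\Sigma F^*\vartheta=2\int_\Sigma\Omega(\dot F,dF,dF)+\sum_PJ_P,\qquad J_P=\oint_{|\xi|=1}\vartheta(dF,\dot F).
\end{equation}
Here $\Omega(\dot F,dF,dF)$ denotes the pull-back of the contraction of $\Omega$ with $\dot F$.

The two integrands over $\Sigma$ are pull-backs of forms of type $(2,0)$. They vanish wherever $F$ is holomorphic for the complex structure $\mu$. By \eqref{eq:V}, the failure of holomorphy is $o\alpha$. Hence $\int F^*\vartheta=o\,(I+O(\eps))$, and the first term on the right of \eqref{eq:var} is $O(\eps^2)$.

Now apply the same variation formula to the annulus filling a neck $(P,P')$, mapped holomorphically to the chart at $P$. At its other end this map is $e^\tau F$. Since $\vartheta$ has weight 2 and vanishes on $E$, we get
\[
J_P+e^{2\tau}J_{P'}=0 .
\]
If the plumbing parameter of a node vanishes identically, both terms are zero by Cauchy's theorem. So the nodes contribute nothing to \eqref{eq:var}, and the edge contributes $(1-e^{-2\tau})J_P$. For the edge, $J_P=I+O(\eps)$ by \eqref{eq:res}. The terms of order $\eps$ in \eqref{eq:var} now give $2\kappa I=2cI$.
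\end{proof}

\subsection{The cycle: the proof of Lemma \ref{C1}}
Put $x_j=T\eps_{e_j}$, and let $x=(x_j)$ range over a fixed ball in the sup norm. Consider indices $5\leq j\leq T-5$, and set all $u_v=0$ for the moment. By Lemma~\ref{R1}, the linear part of $\tau_{e_j}$ and the quadratic part of $o_{v_j}$ are fixed forms in finitely many variables $\eps_{e_{j+i}}$. The same forms occur for a long cycle with all edges of type $z_1$. When its parameters $\eps_e$ are all equal, the solution on that cycle is pulled back from the graph of Lemma~\ref{R3}. So both forms take the value $c$ at $(1,\dots,1)$. Denote the quadratic form at $j$ by $Q_j$, and put $Q_j=0$ for the remaining indices.

Restoring the $u_v$ changes each $o_v$ and $\tau_e$ by $O(T^{-3})$. The system \eqref{eq:cycle} is therefore equivalent to the vanishing of
\begin{align*}
T\sum_{i=1}^jo_{v_i}&=x_j-x_0+\frac1T\sum_{i=1}^jQ_i(x)+O(1/T)\qquad(1\leq j<T),\\
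T\,o_{v_T}&=r^2x_T-x_{T-1}+O(1/T),\\
T\,o_{v_{T+1}}&=x_{T+1}-x_T+O(1/T),\\
\sum_j\tau_{e_j}+\Log r&=\frac cT\sum_{j<T}x_j+\Log r+O(1/T).
\end{align*}
The error terms are holomorphic in $x$, so their derivatives are also $O(1/T)$.

Let $A=(r^{-1}-1)/c$. Since $r\notin\R$, the segment $1+cAs$, for $0\leq s\leq1$, does not meet $(-\infty,0]$. The function $x(s)=A/(1+cAs)$ satisfies
\[
x'=-cx^2,\qquad x(1)=rA,\qquad c\int_0^1x(s)\,ds=-\Log r .
\]
Hence the vector
\[
x^0_j=x(j/T)\quad(j<T),\qquad x^0_T=x^0_{T+1}=A/r
\]
solves the system up to $O(1/T)$.

Up to an operator of norm $O(1/T)$, the derivative of the system at $x^0$ sends $h$ to
\[
\Big(h_j-h_0+\frac{2c}T\sum_{i=1}^jx^0_ih_i\Big)_{1\leq j<T},\quad r^2h_T-h_{T-1},\quad h_{T+1}-h_T,\quad \frac cT\sum_{j<T}h_j .
\]
Given $h_0$ and all but the last of these quantities, the vector $h$ is determined. It is uniformly bounded in terms of them by the discrete Gronwall inequality. If those quantities vanish and $h_0=1$, then $h_j=(1+cAj/T)^{-2}+O(1/T)$ for $j<T$. The last quantity is then $cr+O(1/T)$, which is bounded away from 0. So the derivative has a uniformly bounded inverse.

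The second derivatives are uniformly bounded as well. By the contraction principle, there is a unique solution near $x^0$. It equals $x^0+O(1/T)$ and depends continuously on the other parameters. Finally, Lemma~\ref{R2} at $v_0$ gives
\[
\eps_{e_*}-o_{v_0}=\frac{x_{T+1}-x_0}{T}+O(T^{-2})=\frac{A(r^{-1}-1)}{T}+O(T^{-2}),
\]
which is \eqref{eq:load}.\qed

\section{The normal bundle calculation}\label{sec:calc}

To prove Theorem~\ref{thm:general}, we construct blocks from line subbundles of $N$ on a double cover. Put $m=g-1$. Let $\pi:C'\to C$ be a connected \'etale double cover, so that $C'$ has genus $2m+1$. We write $N$ also for the pull-back to $C'$, where $\det N=\omega_{C'}$.

Let $L_1,L_2\subset N$ be distinct line subbundles of degree $m$ on $C'$. The zero divisor $Z$ of $L_1\otimes L_2\to\det N$ has degree $2m$. The fibers of $L_1$ and $L_2$ coincide over $Z$, so the values of sections of $L_1^3$ and $L_2^3$ can be compared there. Let $p,q$ be distinct points of $Z$. We consider the following conditions.
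\begin{enumerate}
\item[(a)] $Z$ is reduced, $H^0(L_i^2)=0$, and $H^1(L_i^3)=0$. Then $V_i=H^0(L_i^3)$ has dimension $m$.
\item[(b)] The $2m-1$ equations $b_1(z)=b_2(z)$, for $z\in Z\setminus\{q\}$, are independent on $V_1\oplus V_2$. Their solution $(a_1,a_2)$, unique up to scale, consists of sections with simple zeros, none lying in $Z$.
\item[(c)] Let $x_i$ be cube roots of $a_i$ near $p$ with $x_1(p)=x_2(p)$, and let $\Delta=x_1-x_2$, a local section of $N$. There is no nonzero $\sigma\in H^0(C',N(p))$ such that $\Delta\wedge\sigma$ vanishes to order at least 2 at $p$.
\item[(d)] $H^0(C',N)=0$.
\end{enumerate}

\subsection{Triple covers}

\begin{proposition}\label{prop:triple}
If \textup{(a)--(d)} hold, then $Y$ carries a block.
\end{proposition}

\begin{proof}
Let $D_i$ be the curve $x^3=a_i$ in the total space of $L_i$. It is a nonsingular connected triple cover of $C'$, immersed in $Y$. Let $\zeta$ be a primitive cube root of unity.

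Near $z\in Z\setminus\{q\}$, the sheets of $D_i$ are the graphs of $\zeta^kx_i(t)$ for $k=0,1,2$. Here $t$ is a coordinate centered at $z$, and $x_1(0)=x_2(0)$. Put $\Delta=x_1-x_2$. Since $Z$ is reduced, $x_1\wedge x_2$ has a simple zero. Hence
\[
x_1(0)\wedge\Delta'(0)\neq0 ,
\]
and the two sheets with index $k$ form a crossing of ratio 1. In the same way, any point of $D_1$ and any point of $D_2$ over $q$ form a crossing. The three ratios which occur have the same cube, so one of them is not real. This gives $w$.

Let $B$ be obtained from $D_1\sqcup D_2$ by joining the sheets $k=0$ over each point of $Z\setminus\{q\}$. Let $z_1$ and $z_2$ be the crossings of the sheets $k=1$ and $k=2$ over $p$. It remains to compute $h^0(N_B)$ and $h^0(N_{\overline B})$.

We first consider $D=D_i$ by itself, with $L=L_i$ and $M=N/L=\omega_{C'}L^{-1}$. The bundle $N_D$ is an extension of the pull-back of $M$ by the pull-back of $L^3$. Its push-forward to $C'$ splits into eigenbundles $\mathcal E_0\oplus\mathcal E_1\oplus\mathcal E_2$. Away from the branch points, a section of $\mathcal E_j$ is a vertical field equal to $\zeta^{jk}\nu_j(t)$ on sheet $k$, with $\nu_j$ a section of $N$. We have
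\begin{gather*}
\mathcal E_0\cong N,\qquad 0\to L^3\to\mathcal E_1\to\omega_{C'}L^{-2}\to0,\\
0\to L^2\to\mathcal E_2\to\omega_{C'}L^{-3}\to0 .
\end{gather*}
Indeed, the fields $\partial_x$, $x\partial_x$, $x^2\partial_x$ along $L$ change the equation $x^3-a$ by $3x^2$, $3a$, $3ax$, and these determine the summands of the push-forward of $L^3$ belonging to $\mathcal E_0,\mathcal E_1,\mathcal E_2$. By (a), (d) and Serre duality,
\[
H^0(\mathcal E_0)=H^0(\mathcal E_2)=0,\qquad H^0(\mathcal E_1)=V_i .
\]
The section $b\in V_i$ corresponds to the vertical field $(b/3a_i)\,x$.

Now let $\nu$ be a section of $N_B$ or of $N_{\overline B}$. By (N1), on sheet $k$ over $z$ it has polar part $\eps_{z,k}\Delta'(0)/t$ on $D_1$, and the opposite polar part on $D_2$. We put $\eps_{z,k}=0$ if there is no node. Condition (N2), with $\psi=(\Delta/t)\wedge(x-\zeta^kx_1(t))$, says that
\begin{equation}\label{eq:match}
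(\Delta/t)\wedge\big(\nu|_{D_1}-\nu|_{D_2}\big)\quad\text{vanishes at }t=0
\end{equation}
on each sheet carrying a node.

The form $\Omega$ pairs $\nu$ with any $b\in V_i$ to give a meromorphic 1--form on $D_i$. The residue theorem yields
\[
\sum_{z\neq q}\frac{b(z)}{a_i(z)}\,\big(x_1(0)\wedge\Delta'(0)\big)_z\sum_k\zeta^k\eps_{z,k}=0
\]
for $i=1,2$ and all $b\in V_i$. By the independence in (b), we conclude that
\begin{equation}\label{eq:stress}
\sum_k\zeta^k\eps_{z,k}=0\qquad\text{for each }z .
\end{equation}

For $B$, this shows that $\nu$ has no poles. So $\nu$ is given by a pair $(b_1,b_2)$, and \eqref{eq:match} becomes $b_1(z)=b_2(z)$. By (b), $h^0(N_B)=1$.

For $\overline B$, the only possible poles lie over $p$, and $\eps_{p,0}+\zeta\eps_{p,1}=0$. The polar part of the $\mathcal E_2$ component of $\nu$ is a multiple of the sum \eqref{eq:stress}. So this component is holomorphic, and hence zero. By (d), there is a unique $\sigma\in H^0(N(p))$ with polar part $\Delta'(0)/t$. The $\mathcal E_0$ component of $\nu$ is $\lambda\sigma$ on $D_1$ and $-\lambda\sigma$ on $D_2$, where $3\lambda=\eps_{p,0}+\eps_{p,1}$.

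On sheet $k$, the value in \eqref{eq:match} has the form $m_0+\zeta^km_1$, where $m_j$ comes from $\mathcal E_j$. It vanishes for $k=0$ and $k=1$, so
\[
0=m_0=2\lambda\,\big((\Delta/t)\wedge\sigma\big)(p).
\]
By (c), $\lambda=0$. Hence $\eps_{p,0}=\eps_{p,1}=0$, and $\nu$ is a section of $N_B$. So $h^0(N_{\overline B})=1$.
\end{proof}

\subsection{An example over every curve}

\begin{proposition}\label{prop:example}
For every $\pi:C'\to C$, there is a bundle $N$ on $C$ with $\det N\cong\omega_C$, together with $L_1,L_2,p,q$, satisfying \textup{(a)}, \textup{(b)} and \textup{(c)}.
\end{proposition}

\begin{proof}
Let $\iota$ be the involution of $C'$, and let $\eta=\det\pi_*\OO_{C'}$. Choose general points $p_1,\dots,p_m\in C'$, with images $\bar p_i$ in $C$. Put
\[
Z_+=\sum p_i,\qquad Z_-=\iota Z_+,\qquad \bar Z=\sum\bar p_i,\qquad p=p_m,\qquad q=\iota p_1 .
\]
Let $\mathcal P$ be a component of the set of line bundles $L$ on $C'$ with $\Nm L=\omega_C\otimes\eta(-\bar Z)$. It is a translate of the Prym variety and has dimension $m$ \cite{Mu}.

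\emph{General position.} If a line bundle on $C$ has degree $2m$ and is not $\omega_C$, its linear system has dimension $m-1$. The effective line bundles on $C'$ with that norm then form a set of dimension at most $m-1$. Consequently, for general $L\in\mathcal P$, none of the following bundles of degree $2m$ has a section:
\begin{equation}\label{eq:gp}
L^2,\qquad L(Z_+),\qquad L^3(-p_2-\dots-p_m-z)\quad\text{for }z\in\{p_1,\,p_m,\,\iota p_1,\dots,\iota p_m\}.
\end{equation}
In particular $H^1(L^3)=0$, and evaluation on $Z_+$ is an isomorphism on $H^0(L^3)$.

The bundle $\Nm L^3=\omega_C^3\otimes\eta(-3\bar Z)$ has degree $3m$ and is base point free. For $g\geq3$ this follows from the degree. For $g=2$, a base point would give a section of $\omega_C^2\otimes\eta$ vanishing to order 3 at the general point $\bar p_1$. This is impossible, since $h^0(\omega_C^2\otimes\eta)=3$.

The pairs $(L,\operatorname{div}a)$, with $L$ general and $0\neq a\in H^0(L^3)$, form a family of dimension $2m-1$. The map to $|\Nm L^3|\cong\PP^{2m-1}$ has finite fibers and so is dominant. Hence, for a general pair, $a$ has simple zeros and none of them lies in $Z_++Z_-$.

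\emph{A degenerate pair.} We claim that general pairs $(L,a)$ can be made to converge to a pair $(L_0,a_0)$ such that
\begin{equation}\label{eq:deg}
H^0(L_0(Z_+))=0,\qquad a_0\text{ has a simple zero at }p,\qquad a_0(\iota p)\neq0 .
\end{equation}
If $m\geq2$, keep $L=L_0$ general, and let $a_0$ be the section vanishing at $p_2,\dots,p_m$. By \eqref{eq:gp}, its zero at $p_m$ is simple, and it is nonzero at $p_1$ and on $Z_-$.

If $m=1$, then $h^0(\omega_C^3\otimes\eta)=5$, so some section vanishes to order exactly 4 at $\bar p_1$. Lift its other two zeros to points $z',z''\in C'$. Since $\Nm$ is surjective on 3--torsion, $\OO(p+z'+z'')$ has a cube root $L_0$ with the prescribed norm. We take $\mathcal P$ to contain $L_0$, and $a_0$ to have divisor $p+z'+z''$. We have $H^1(L_0^3)=0$, since otherwise $\Nm L_0^3$ would be $\omega_C^2$ minus a point and would have a base point. So $a_0$ deforms with $L_0$. If $L_0(p)$ were effective, it would be one of the finitely many effective bundles with norm $\omega_C\otimes\eta$. Its cube has four independent sections, and one of them would vanish to order 4 at $p$. This is impossible for general $p$. The claim is proved.

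\emph{The bundle.} Let $(L,a)$ be a general pair close to $(L_0,a_0)$. Choose isomorphisms $\lambda_i:L_{p_i}\to L_{\iota p_i}$ with $\lambda_i^3a(p_i)=a(\iota p_i)$. There are three choices for each $i$. Let $N$ be the sheaf on $C$ of sections $s$ of $\pi_*L$ with at most simple poles along $\bar Z$, subject to
\[
\Res_{\iota p_i}s+\lambda_i\Res_{p_i}s=0 .
\]
Then $\det N=\Nm L\otimes\eta(\bar Z)=\omega_C$.

On $C'$, the bundle $N$ contains $L_1=L$ and $L_2=\iota^*L$ as subbundles, with $Z=Z_++Z_-$. Its local sections are the pairs $(s_1,s_2)$ with at most simple poles on $Z$ such that $s_2+\lambda_is_1$ is regular at $p_i$, and $s_1+\lambda_is_2$ is regular at $\iota p_i$. The fibers of $L_1$ and $L_2$ over $Z$ are identified by the $\lambda_i$. Thus $a_1=a$ and $a_2=\iota^*a$ agree on $Z$. Condition (a) holds by \eqref{eq:gp}.

\emph{Condition \textup{(b)}.} Define a matrix $G$ by
\[
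(b/a)(\iota p_i)=\sum_jG_{ij}\,(b/a)(p_j)\qquad\text{for all }b\in H^0(L^3).
\]
Use the coordinates $y_i=(b_1/a)(p_i)$ and $y_i'=(\iota^*b_2/a)(p_i)$ on $V_1\oplus V_2$. The equations in (b) are $y=Gy'$ and $y'=Gy$, with the first equation of the second group omitted. If $m=1$, then $G=1$. If $m\geq2$, then $(Gy)_i\to y_1$ as $a\to a_0$. In either case the limiting equations are
\[
y_i=y_1'\quad(i\geq1),\qquad y_i'=y_1\quad(i\geq2).
\]
They are independent, so (b) holds for $(L,a)$ close to $(L_0,a_0)$.

\emph{Condition \textup{(c)}.} Trivialize $L$ near the points of $Z$. Near $p$, write $x_2/x_1=\lambda_m\varrho(t)$, where
\[
\varrho=1+\varrho_1t+\varrho_2t^2+\cdots
\]
does not depend on the choice of the $\lambda_i$. The bundle $\det N$ is generated at $p$ by $x_1x_2/t$. So (c) fails exactly when there is a nonzero pair
\[
(\sigma_1,\sigma_2)\in H^0(L_1(Z+p))\oplus H^0(L_2(Z+p))
\]
which satisfies the regularity conditions above at the $2m-1$ points of $Z\setminus\{p\}$, and also
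\[
\sigma_2+\lambda_m\varrho\,\sigma_1=O(t)\quad\text{at }p .
\]
This is a system of $2m+2$ linear equations in $2m+2$ unknowns.

Suppose that its determinant vanishes for all $3^m$ choices of the $\lambda_i$. The determinant has degree at most 2 in each of $\lambda_1,\dots,\lambda_{m-1}$. It therefore still vanishes when these are replaced by 0. After that, take $\lambda_m\sigma_1$ as the unknown in place of $\sigma_1$. Only the equation at $\iota p$ then involves $\lambda_m$, and it is of degree 1 in $\lambda_m^2$. So we may replace $\lambda_m^2$ by 0 as well. We obtain a nonzero pair
\[
\sigma_1\in H^0(L_1(Z_++p)),\qquad\sigma_2\in H^0(L_2(Z_-+2p)),\qquad\sigma_2+\varrho\,\sigma_1=O(t).
\]

The bundles $L_1(Z_+)$ and $L_2(Z_-)$ have no cohomology. Hence $\sigma_2$ is determined by its polar part at $p$, and $\sigma_1$ is nonzero, unique up to scale, and has a double pole at $p$. The constant term of $\sigma_2$ is a linear function of its polar part. This gives a relation
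\[
\varrho_2+c_1\varrho_1+c_0=0 ,
\]
in which $c_0$ and $c_1$ depend only on $L$. They remain bounded as $L\to L_0$, by \eqref{eq:deg}.

As $(L,a)\to(L_0,a_0)$, a simple zero $t=-h$ of $a$ tends to $p$. By \eqref{eq:deg}, $\varrho$ is $(1+t/h)^{-1/3}$ times a series with bounded coefficients. Therefore
\[
\varrho_1=-\frac1{3h}+O(1),\qquad\varrho_2=\frac2{9h^2}+O(1/|h|),
\]
and the relation fails for small $h$. So (c) holds for some choice of the $\lambda_i$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:general}}\label{sec:proof}
Consider the stack of data $(C,N,\pi,L_1,L_2,p,q)$ satisfying (a). It maps to the stack of all pairs $(C,N)$ with $\det N\cong\omega_C$. The deformations and obstructions of the subbundle $L_i$ are given by the cohomology of
\[
\mathcal Hom(L_i,N/L_i)=\omega_{C'}L_i^{-2},
\]
which vanishes by (a). The cover $\pi$ and the points $p,q$ deform uniquely. So the map is \'etale, and in particular open. Conditions (b), (c) and (d) are Zariski open.

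Fix $C$ and $\pi$. The stack of bundles on $C$ with determinant $\omega_C$ is irreducible. By Proposition~\ref{prop:example}, a nonempty open set of these bundles admits data satisfying (a), (b) and (c). Stability is also a nonempty open condition. So is (d), as one sees from $N=M\oplus\omega_CM^{-1}$ with $M$ general of degree $g-1$.

Let $\U_g^\circ$ be the set of stable pairs which admit data satisfying (a)--(d). It is open and meets the fiber over every curve. Its members have $H^0(N)=0$ by (d), and carry blocks by Proposition~\ref{prop:triple}.\qed

\subsection{Proof of Corollary~\ref{cor:quintic}}
A nondegenerate nonsingular curve $C\subset\PP^4$ of degree 6 and genus 2 is projectively normal and is cut out by quadrics \cite{SD}. We use the following vanishing theorem \cite{BEL}. If a nonsingular subvariety of codimension $e$ in $\PP^n$, with ideal sheaf $\mathcal I$, is cut out scheme-theoretically by quadrics, then $H^1(\mathcal I^2(k))=0$ for $k\geq2e+2-n$. In our case it shows that
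\[
H^0(\mathcal I_C(5))\to H^0(N_{C/\PP^4}^*(5))
\]
is surjective.

Let $(C,N)\in\U_2^\circ$, and embed $C$ by a line bundle of degree 6. The bundle $N^*(1)$ is stable of slope 5, and so is globally generated. Hence so is $\mathcal Hom(N,N_{C/\PP^4})$, which is a quotient of $N^*(1)^{\oplus5}$. A general map $N\to N_{C/\PP^4}$ is then injective on every fiber. Its cokernel is $\OO_C(5)$, by comparison of determinants.

The quotient map comes from a quintic which is nonsingular along $C$ and in which $C$ has normal bundle $N$. The linear system $|\mathcal I_C^2(5)|$ has base locus $C$. Adding a general member of it to the equation makes the quintic nonsingular everywhere, by Bertini's theorem, without changing $N$.

The curves $C$ form an irreducible family of dimension 29, and each imposes 29 conditions on quintics. So the variety of pairs $C\subset X$, with $X$ a nonsingular quintic, is irreducible and has the same dimension as the space of quintics. The pairs with $(C,N_{C/X})\in\U_2^\circ$ form a nonempty open subset. On this subset $H^0(N_{C/X})=0$, so its projection to the space of quintics is unramified and hence dominant. The complement has smaller dimension and does not dominate. Thus a general quintic contains such curves, and Theorem~\ref{thm:main} applies to all of them.\qed

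\end{document}
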